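# Renormalized flows of superprocesses with pointwise competition

Claude

*Autonomous unpublished manuscript*

**Abstract.** A family of continuous measure-valued Markov processes is constructed that gives a meaning to the equation
$$\partial_tu=\tfrac12\Delta u+(\infty+q)u-\tfrac12u^2+\sqrt u\,\dot W$$
in space dimensions two and three. The processes are scaling limits of a long-range oriented percolation whose growth rate diverges at a precise speed. They are self-dual, lack the branching property and increase with $q$. The family is a spatial, interacting counterpart of the flows of Li [*Ann. Probab.* **42** (2014) 41–79], and it realizes the Reggeon field theory of directed percolation as a stochastic process.

## 1. Introduction

The continuous-state branching processes with mechanisms $\phi_q(\lambda)=\lambda^2/2-q\lambda$ can be built on one probability space so that they increase with the growth rate $q$. Behind this coupling is percolation on a family tree. The resulting tree-valued processes were studied by Aldous and Pitman (1998) and Abraham and Delmas (2012). Li (2014) obtained the population sizes as the solution flow of a system of stochastic equations and identified the flow as a path-valued branching process.

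Competition destroys the branching property. Without spatial structure it can still be described by pruning; see Le, Pardoux and Wakolbinger (2013), Berestycki, Fittipaldi and Fontbona (2018) and Li, Pardoux and Wakolbinger (2022). If individuals move in $\mathbb R^d$ and compete with those at the same point, the density should solve
$$\partial_tu=\tfrac12\Delta u+\theta u-\tfrac12u^2+\sqrt u\,\dot W,\tag{1.1}$$
where $\dot W$ is a time–space white noise. This is the Langevin form of Reggeon field theory, the continuum model of directed percolation; see Cardy and Sugar (1980) and Janssen (1981). For $d=1$, Mueller and Tribe (1995) derived (1.1) from the long-range contact process.

For $d\ge2$, super-Brownian motion has no density [Dawson and Hochberg (1979)], so $u^2$ is undefined. Earlier work avoids this term in several ways. Hutzenthaler and Wakolbinger (2007) use a lattice, and Etheridge (2004) smooths the competition. Evans and Perkins (1994) and Mytnik (1999) let two different species compete. Durrett and Perkins (1999) observe the contact process on a shorter scale, where competition leaves only a constant killing rate. We know of no construction of (1.1) itself for $d\ge2$.

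In this paper, we construct it for $d=2$ and $d=3$, the two singular dimensions below the upper critical dimension four. Let $p_t$ and $P_t$ be the kernel and semigroup of Brownian motion. Let $\varepsilon=1/N$ with $N$ an integer, and put $\pi=\varepsilon p_{\varepsilon/2}$. Given $X_t$, set $X_{t+\varepsilon}=\sum_z\pi(\cdot-z)$, where $z$ runs over a Poisson process with intensity
$$a\varepsilon^{-2}\bigl(1-e^{-\pi*X_t(z)}\bigr)dz,\qquad a=e^{\varepsilon(\theta_\varepsilon+q)}.\tag{1.2}$$
Thus seeds disperse, and each habitable site supports at most one individual. Expanding the exponential gives (1.1) formally. We shall define constants
$$\theta_\varepsilon=\frac1{8\pi}\log\frac1\varepsilon+O(1)\quad(d=2),\qquad\theta_\varepsilon=\frac{\zeta(3/2)}{16\pi^{3/2}}\,\varepsilon^{-1/2}+O(\varepsilon^{-1/10})\quad(d=3),\tag{1.3}$$
where $\pi$ denotes the usual number. We prove that, for every $q\in\mathbb R$, the chain converges as $N\to\infty$ to a continuous measure-valued process (Theorem 5.2). No subsequence is needed. The limit is Markov and self-dual (Theorem 5.3). Its short-time expansion displays each term of (1.1), including the infinite growth rate (Theorem 6.1). The convergence is joint in $q$ and yields an increasing flow (Theorem 7.1). We treat only the model (1.2), with bounded integrable initial densities, and do not study the survival transition of the limit.

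The proof first renormalizes the formal perturbation series by an induction over scales, in the spirit of Polchinski (1984). We do not sum this series. Instead, tree-graph bounds of the kind introduced by Aizenman and Newman (1984) show that it is accurate to every order over short times, uniformly in $\varepsilon$. Duality then carries the comparison to all times. Perturbation theory was combined with inequalities by Brydges, Fröhlich and Sokal (1983) for $\varphi^4_3$, and by Bolthausen (1993) for the polymer measure. The use of an approximating dual follows Mytnik (1998).

Section 2 contains the percolation estimates, and Section 3 the formal series. They are compared in Section 4. The limit is constructed in Section 5 and identified at short times in Section 6. Section 7 deals with the flow.

Throughout, $d\in\{2,3\}$ and
$$R=\frac4{4-d},\qquad\alpha=\frac9{10R},\qquad\delta=\frac1{10},\qquad\mathbb T=\{\varepsilon,2\varepsilon,\dots\}.$$
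Let $\mathcal B$ be the set of nonnegative bounded integrable functions on $\mathbb R^d$. A kernel $K$ on $(\mathbb R^d)^m\times(\mathbb R^d)^n$ is said to have $m+n$ *legs*. Kernels are composed from left to right, and $\|K\|$ is the $L^2$ operator norm of $|K|$. Times lie in a fixed bounded interval $[0,T]$, and $\varepsilon$ is small. Constants, including those implicit in $\lesssim$, never depend on $\varepsilon$ or on the times.

## 2. The percolation model

In this section, we realize (1.2) as a percolation cluster and bound its Taylor coefficients. Here $a\in(0,2]$ is arbitrary.

Let $\Lambda_1,\Lambda_2,\dots$ be independent Poisson processes on $\mathbb R^d$ with intensity $a\varepsilon^{-2}dz$. The points of $\Lambda_j$ are *vertices* at time $(j-\frac12)\varepsilon$. From $z\in\Lambda_j$ to $z'\in\Lambda_{j+1}$ draw a Poisson number of arrows with mean $\pi*\pi(z'-z)$.

Fix $f,g\in\mathcal B$ and $t=j\varepsilon$. Put a Poisson number of *seeds* with mean $\pi*f(z)$ on each $z\in\Lambda_1$, and of *marks* with mean $\pi*g(z)$ on each $z\in\Lambda_j$. Summing $\pi(\cdot-z)$ over the vertices of $\Lambda_j$ reached from a seed gives the chain $X_t$ started from $f$. Reversing the arrows gives the duality
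$$G_t(f,g):=\mathbf E_fe^{-\langle X_t,g\rangle}=\mathbf P\{\text{no seed is joined to a mark}\}=G_t(g,f).\tag{2.1}$$

If $H$ depends on the graph and on $(z,z')\in\Lambda_1^m\times\Lambda_j^n$, with repetitions allowed, define the kernel
$$\mathcal E[H](x,y)=\mathbf E\sum_{z,z'}H\prod_{i=1}^m\pi(x_i-z_i)\prod_{l=1}^n\pi(z'_l-y_l).$$
Call $(z,z')$ *covered* if every $z_i$ is joined to some $z'_l$ and every $z'_l$ is reached from some $z_i$. For sets of indices $I,J$, write $I\not\to J$ if no $z_i$ with $i\in I$ is joined to a $z'_l$ with $l\in J$. For $m,n\ge1$ put
$$V_t^{m,n}=\mathcal E[1_{\rm covered}],\qquad U_t^{m,n}=\frac1{m!}\,\mathcal E\Bigl[\sum_{I,J}(-1)^{m-|I|-|J|}1_{\{I\not\to J\}}\Bigr].$$
The alternating sum vanishes unless $(z,z')$ is covered, so $|U_t^{m,n}|\le2^{m+n}V_t^{m,n}$. The Taylor series of $G_t$ at zero is
$$1+\sum_{m,n\ge1}\frac{(-1)^n}{n!}f^{\otimes m}U_t^{m,n}g^{\otimes n}.\tag{2.2}$$
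Write $W_t(y-x)=U^{1,1}_t(x,y)=V_t^{1,1}(x,y)$. A union bound over the arrows crossing time $t$ gives
$$W_\varepsilon=ap_\varepsilon,\qquad W_{t+s}\le W_t*W_s.\tag{2.3}$$

**Proposition 2.1.** *For $t,s\in\mathbb T$ and $M\ge1$, we have pointwise*
$$\mathbf E_fX_t^{\otimes n}\le\sum_{m\le n}f^{\otimes m}V_t^{m,n},\tag{2.4}$$
$$\Bigl|\mathbf E_fX_t^{\otimes n}-\sum_{m\le M}f^{\otimes m}U_t^{m,n}\Bigr|\le2^{M+1}\sum_{m=M+1}^{M+1+n}f^{\otimes m}V_t^{m,n},\tag{2.5}$$
$$\Bigl|U_{t+s}^{m,n}-\sum_{k\le M}U_t^{m,k}U_s^{k,n}\Bigr|\le2^{m+n}\sum_{k=M+1}^{M+1+m+n}V_t^{m,k}V_s^{k,n}.\tag{2.6}$$

*Proof.* The function $X_t^{\otimes n}(y)$ is the sum over $z'$ of $H\prod_l\pi(z'_l-y_l)$, where $H$ indicates that every $z'_l$ is reached from a seed. If $H=1$, some $m\le n$ seeds form a covered pair with $z'$. Mecke's formula gives (2.4).

Now replace $f$ by $\lambda f$ and condition on the graph. The $k$th derivative of $\mathbf EH$ in $\lambda$ is a sum over $z\in\Lambda_1^k$, with weights $\prod_i\pi*f(z_i)$, of the expected $k$-fold difference of $H$ under addition of seeds at $z_1,\dots,z_k$. At $\lambda=0$ this produces $k!f^{\otimes k}U_t^{k,n}$. In general the difference has modulus at most $2^k$. It vanishes unless $z$, enlarged by at most $n$ existing seeds, forms a covered pair with $z'$. Taylor's formula gives (2.5).

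For (2.6), let $\nu(I,J)$ count the arrows crossing time $t$ that lie on a path from $I$ to $J$. By Bonferroni's inequalities,
$$1_{\{I\not\to J\}}=\sum_{k=0}^M(-1)^k\binom{\nu(I,J)}k+\rho(I,J),\qquad|\rho(I,J)|\le\binom{\nu(I,J)}{M+1},$$
and $\rho$ is a function of $\nu$. The graphs before and after time $t$ are independent. Given them, $\nu(I,J)$ is Poisson with mean $\langle X^I,Y^J\rangle$. Here $X^I$ and $Y^J$ are the sums of $\pi(\cdot-z)$ over the vertices next to time $t$ in the forward cluster of $I$ and the backward cluster of $J$. Hence the $k$th term contributes $U_t^{m,k}U_s^{k,n}$.

The alternating sum of $\rho(I,J)$ vanishes unless $(z,z')$ is covered. In that case, take any $M+1$ of the counted arrows. For each $z_i$ and $z'_l$, add one that lies on a connecting path through that vertex. We obtain $k\le M+1+m+n$ arrows whose endpoints make both halves covered. The expected weighted number of such $k$-sets is at most $V_t^{m,k}V_s^{k,n}/k!$, and each arises at most $\binom k{M+1}\le k!$ times. ∎

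We shall use the inequality of van den Berg and Kesten (1985) in the following form. Add finitely many vertices to the graph. The probability that prescribed pairs of them are joined by paths sharing no arrows or interior vertices, and avoiding the other added vertices, is at most the product of the individual connection probabilities. This follows from the discrete inequality by discretizing space; see also Heydenreich et al. (2019).

**Proposition 2.2.** *Suppose that $A\ge2$ and*
$$W_s\le Ap_{As}\quad\text{for all }s\in\mathbb T\text{ with }s\le t.\tag{2.7}$$
*Then $\|V_t^{m,n}\|\le e^{C(m+n)^2}t^{|m-n|/R}$, where $C$ depends only on $A$ and $T$.*

*Proof.* Attach terminals $x_i\to z_i$ at time $0$ and $z'_l\to y_l$ at time $t$. Suppose that $(z,z')$ is covered. From each $x_i$ in turn, follow a path toward some $y_l$, stopping if it meets the paths already drawn. Then do the same backward from each unused $y_l$. The result is a forest whose leaves are the terminals. Every other vertex has both an incoming and an outgoing edge.

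By a union bound and (2.7), two added vertices at time distance $s$ are joined with probability at most $C\varepsilon^2p_{As}$, evaluated at their displacement. Apply Mecke's formula to the branch points and to $z,z'$, and the van den Berg–Kesten inequality to the segments between them. Then integrate out the vertices of degree two. This bounds $V_t^{m,n}$ by $C^{m+n}$ times a sum over at most $e^{C(m+n)^2}$ oriented forests. In each, an edge of duration $s\ge\varepsilon/2$ carries $p_{As}$. An internal vertex has degree $D\ge3$ and weight $\varepsilon^{D-2}$; its position is integrated and its time is summed.

Fix the times and split each edge in half. The forest is then a composition of vertex operators. By Cauchy–Schwarz, the map
$$F\mapsto\bigl[(P_{s_1}\otimes\dots\otimes P_{s_i})F\bigr](z,\dots,z)$$
has $L^2$ norm at most $\prod_{l\ge2}\|p_{s_l}\|_2$. So a vertex costs $Cs^{-d/4}$ for each adjacent edge of duration $s$, except for one incoming and one outgoing edge of our choice.

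Root each tree at a terminal, and always exempt the edge toward the root. At a vertex of degree $D$, bound all but one of the $D-2$ remaining factors by $C\varepsilon^{-d/4}$. Now sum over the times, beginning with the vertices nearest the root. Since $\varepsilon\sum_ss^{-d/4}\lesssim t^{1/R}$, each vertex contributes at most $C^Dt^{(D-2)/R}$. A forest with $c$ components has $\sum(D-2)=m+n-2c\ge|m-n|$. ∎

## 3. The renormalized series

In this section, we define $\theta_\varepsilon$ and estimate the formal series. Let $h$ be a formal variable, and put
$$a(h)=\exp\{\varepsilon(\theta_1h^2+\theta_2h^4+qh^R)\},$$
$$\Gamma_\varepsilon(f,g)=\frac{a(h)}{(h\varepsilon)^2}\int(1-e^{-h\pi*f})(1-e^{-h\pi*g})\,dz,\tag{3.1}$$
with $\theta_2=0$ if $d=2$. At $h=1$ we have $e^{-\Gamma_\varepsilon}=G_\varepsilon$, with $\theta_\varepsilon=\theta_1+\theta_2$.

Expanding $e^{-\Gamma_\varepsilon}$ as in (2.2) gives an array $\sum_rh^rU_{\varepsilon,r}^{m,n}$, whose $r$th coefficient vanishes for $|m-n|>r$. For $t=j\varepsilon$, let $\sum_rh^rU_{t,r}$ be its $j$th matrix power. At each order this involves only finite sums. Write the corresponding series (2.2) as $e^{-\Gamma_t}$, where $\Gamma_t=\sum_rh^r\Gamma_{t,r}$. Then $\Gamma_{t,0}(f,g)=\langle f,P_tg\rangle$. In terms of
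$$\widehat G_t=\sum_{r\ge0}h^r\widehat G_{t,r}:=\exp\Bigl\{-\sum_{r\ge1}h^r\Gamma_{t,r}\Bigr\},$$
matrix multiplication reads
$$\widehat G_{t+s}(f,g)=\exp\Bigl\{-\int\frac{\partial}{\partial\psi(x)}\frac{\partial}{\partial\chi(x)}dx\Bigr\}\widehat G_t(f,\psi)\widehat G_s(\chi,g)\Big|_{\psi=P_sg,\ \chi=P_tf}.$$
Taking the logarithm keeps the connected terms. Hence
$$\Gamma_{t+s,r}(f,g)=\Gamma_{t,r}(f,P_sg)+\Gamma_{s,r}(P_tf,g)+S_{t,s,r}(f,g),\qquad r\ge1.\tag{3.2}$$
Here $S_{t,s,r}$ is a fixed finite linear combination of connected diagrams. Each contains at least two kernels of $\Gamma_t$ or $\Gamma_s$, with positive orders adding up to $r$. Some $\psi$-legs are contracted with $\chi$-legs, and the others are evaluated as above.

By induction, each kernel of $\Gamma_{t,r}$ has at least one $f$-leg and one $g$-leg. Its number of legs is at most $r+2$ and has the parity of $r$. It is invariant under translations and under $x\mapsto-x$. In particular, the two-leg kernel is a convolution. Let $\kappa_r(t)$ be its integral.

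For even $r\le R$, the constant $\theta_{r/2}$ enters $\kappa_r(t)$ as $\theta_{r/2}t$, and $q$ first enters $\kappa_R(t)$, as $qt$. We therefore define $\theta_1,\theta_2$, independently of $q$, by
$$\kappa_r(1)=q1_{\{r=R\}},\qquad r\le R\text{ even}.\tag{3.3}$$
The first terms follow from (3.1) and (3.2):
$$\Gamma_{t,1}(f,g)=-\frac\varepsilon2\sum_u\int\bigl[(P_uf)^2P_{t-u}g+P_uf\,(P_{t-u}g)^2\bigr]dz,\tag{3.4}$$
$$\kappa_2(t)=(\theta_1+q1_{\{d=2\}})t-\frac\varepsilon2\sum_{s\in\mathbb T}(t-s)^+p_{2s}(0),\tag{3.5}$$
where $u$ runs over $\varepsilon/2,3\varepsilon/2,\dots,t-\varepsilon/2$.

For a translation-invariant kernel with $k$ legs, write $K=O_t(c)$ if, for every $b>0$,
$$\|K\|_{L^2(Q_1\times\dots\times Q_k)}\le C_b\,c\,e^{-bD/\sqrt t}$$
for all cubes $Q_i$ of side $\sqrt t$, where $D$ is the diameter of their union. For example, $p_t=O_t(1)$. By Cauchy–Schwarz, $K=O_t(c)$ implies
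$$\int|K(0,x_2,\dots,x_k)|\,e^{b\max|x_i|/\sqrt t}\,dx_2\cdots dx_k\lesssim c\,t^{(k-2)d/4}.\tag{3.6}$$
Call $K$ *irrelevant* if $k\ge3$, or if $k=2$ and $K$ is even with integral zero. Write $K^{u,v}(f,g)=K(P_uf,P_vg)$.

**Proposition 3.1.** *Let $K=O_s(c)$.*

(i) *For $t\ge s$, the blocks of $|K|$ between products of cubes of side $\sqrt t$ have operator norm at most $C_bce^{-bD/\sqrt t}$. In particular, $\|K\|\lesssim c$.*

(ii) *Apply operators with such block bounds to some variables of a tensor product of $O_t$ kernels. If the resulting diagram is connected, it is $O_t$ with the product of the constants.*

(iii) *If $K$ is irrelevant and $t=u+s+v$, then $K^{u,v}=O_t\bigl(c\,(1+(u\wedge v)/s)^{-d/4}\bigr)$.*

*Proof.* Part (i) is Schur's test applied to the blocks between cubes of side $\sqrt s$. Note that $P_u$ obeys the same block bounds with $c=1$ for $u\le t$.

For (ii), assign a cube to every variable and multiply the bounds. By connectedness, the diameters of the factors add up to at least the total diameter, up to $C\sqrt t$. We can therefore sum over the internal cubes and retain any exponential decay.

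For (iii), let $w=u\wedge v$ and suppose first that $w\ge s$. By (3.6), $K^{w,w}=O_w(c(s/w)^{(k-2)d/4})$. In the two-leg case, a second-order Taylor expansion of $p_{2w}$ gives $O_w(cs/w)$. Both exponents are at least $d/4$. It remains to apply the leftover heat operators to $K^{w,w}$, or to $K$ itself if $w<s$. Among the scale of this kernel and the two leftover times, one is comparable to $t$. Apply (ii), with the corresponding factors as the $O_t$ kernels and the others as operators. ∎

**Proposition 3.2.** *Let $t,s$ range over $\mathbb T$.*

(i) *Suppose that $K_t$ is irrelevant, $\beta>1/R$, $K_\varepsilon=O_\varepsilon(\varepsilon^\beta)$ and*
$$K_{t+s}-K_t^{0,s}-K_s^{t,0}=O_{t+s}((t+s)^\beta).$$
*Then $K_t=O_t(t^\beta)$.*

(ii) *Suppose that $|\kappa(t+s)-\kappa(t)-\kappa(s)|\lesssim(t+s)^\beta$. If $\beta>1$ and $|\kappa(\varepsilon)|\lesssim\varepsilon^\beta$, or if $0<\beta<1$ and $|\kappa(1)|\lesssim1$, then $|\kappa(t)|\lesssim t^\beta$.*

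*Proof.* Bisect $[0,t]$ repeatedly, as evenly as the grid allows, down to length $\varepsilon$. This writes $K_t$ as a sum of propagated defects and propagated copies of $K_\varepsilon$. At depth $j$ there are at most $2^j$ terms, of scale comparable to $t2^{-j}$. By Proposition 3.1(iii), they contribute a constant of order
$$(t2^{-j})^\beta\sum_{i\le2^j}i^{-d/4}\lesssim t^\beta2^{-j(\beta-1/R)}.$$
This proves (i). The same bisection proves (ii) for $\beta>1$.

Let $\beta<1$ and $S=\max_{t\le1}|\kappa(t)|$. For $t\le1/2$ we have $|\kappa(t)|\le\frac12|\kappa(2t)|+Ct^\beta$. For $1/2<t<1$ we have $|\kappa(t)|\le|\kappa(1-t)|+C$. Thus $S\le S/2+C$, and iterating the first inequality gives the claim for $t\le1$. Finitely many splittings cover $t\le T$. ∎

A star will denote the model with step $\varepsilon/M$, for an integer $M\ge1$.

**Theorem 3.3.** *For every $r\ge1$, uniformly in $M$ and $t\in\mathbb T$,*
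$$\Gamma_{t,r}=O_t(t^{r\alpha}),\qquad\Gamma_{t,r}-\Gamma^*_{t,r}=O_t(\varepsilon^\delta t^{r\alpha-\delta}).\tag{3.7}$$
*Moreover, (1.3) holds.*

*Proof.* The first term of (3.4) involves the kernel
$$p_{2u}(x_1-x_2)\,p_{t-u/2}\bigl(y-(x_1+x_2)/2\bigr).$$
This is $O_t(u^{-d/4})$, and its derivative in $u$ is $O_t(u^{-1-d/4})$. The Riemann sum is therefore $O_t(t^{1/R})$ and differs from its integral by $O_t(\varepsilon^{1/R})$. The second term is symmetric to the first. This proves (3.7) for $r=1$.

Let $r\ge2$ and assume (3.7) at all lower orders. Apply Proposition 3.1(ii), treating the kernels with the larger time as $O_{t+s}$ kernels and the others as operators. We get
$$S_{t,s,r}=O_{t+s}((t+s)^{r\alpha}),\qquad S_{t,s,r}-S^*_{t,s,r}=O_{t+s}(\varepsilon^\delta(t+s)^{r\alpha-\delta}).$$
Split $\Gamma_{t,r}$ into $\kappa_r(t)p_t$ and an irrelevant part. By (3.2), these satisfy the defect hypotheses of Proposition 3.2 with $\beta=r\alpha>1/R$.

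For even $r\le R$ we have $\beta<1$, so (3.3) gives $|\kappa_r(t)|\lesssim t^{r\alpha}$. At $t=\varepsilon$ this says, successively,
$$|\varepsilon\theta_1|\lesssim\varepsilon^{2\alpha},\qquad|\varepsilon\theta_2|\lesssim\varepsilon^{4\alpha}.\tag{3.8}$$
Thus the coefficient of $h^i$ in $a(h)$ is $O(\varepsilon^{i\alpha})$ at every order reached so far, and at all orders once $r\ge R$. For even $r>R$ we have $\beta>1$, and this supplies the initial condition for $\kappa_r$.

A kernel of $\Gamma_{\varepsilon,r}$ with $k\ge3$ legs is the coefficient of $h^{r-k+2}$ in $a(h)$ times a kernel that is $O_\varepsilon(\varepsilon^{(k-2)/R})$. So it is $O_\varepsilon(\varepsilon^{r\alpha})$. Proposition 3.2(i) now proves the first bound in (3.7).

For the second, apply Proposition 3.2 to $\varepsilon^{-\delta}(\Gamma_{t,r}-\Gamma^*_{t,r})$ with $\beta=r\alpha-\delta$. This exponent still exceeds $1/R$, and for even $r$ it lies on the same side of $1$ as $r\alpha$. The condition at $t=\varepsilon$ follows from the first bound, and that at $t=1$ from (3.3).

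Finally, (3.3) and (3.5) give $\theta_1=\frac\varepsilon2\sum_{s\in\mathbb T}(1-s)^+p_{2s}(0)$. Together with (3.8), this gives (1.3). ∎

## 4. The accuracy of the series

From now on $a=a(1)$, which tends to one by (1.3). In this section, we compare the true kernels with $\widetilde U_t=\sum_{r\le L}U_{t,r}$, where $L$ is fixed.

The kernel $U_{t,r}^{m,n}$ is a combination of tensor products of heat kernels and kernels of $\Gamma_t$. Theorem 3.3 therefore gives
$$\|U_{t,r}^{m,n}\|\le e^{C(m+n)^2}t^{r\alpha},\qquad\Bigl\|\widetilde U_{t+s}^{m,n}-\sum_k\widetilde U_t^{m,k}\widetilde U_s^{k,n}\Bigr\|\le e^{C(m+n)^2}(t+s)^{L\alpha},\tag{4.1}$$
for $r\le L$, with $C$ depending on $L$. By (3.1) and (3.8), the one-step array is entire in $h$, and its $(m,n)$ entry has norm at most $e^{C(m+n)^2}$ for $|h|\le\varepsilon^{-\alpha}$. Cauchy's estimate yields
$$\|U_\varepsilon^{m,n}-\widetilde U_\varepsilon^{m,n}\|\le e^{C(m+n)^2}\varepsilon^{L\alpha}.\tag{4.2}$$

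**Proposition 4.1.** *Suppose that (2.7) holds for some $t\in\mathbb T$ with $t\le1/2$, and that $L\alpha>2$. Then*
$$\|U_t^{m,n}-\widetilde U_t^{m,n}\|\le C\,t^{L\alpha-2},$$
*where $C$ depends only on $A,L,m,n$ and $q$.*

*Proof.* Let $e_k(t)$ be the maximum of $\|U_u^{m,n}-\widetilde U_u^{m,n}\|$ over $m,n\le k$ and $u\in\mathbb T$ with $u\le t$. Put $s=t^2\vee\varepsilon$. Divide $[0,u]$ at grid points $u_j$ into at most $3/t$ intervals of length at most $s$. Consider
$$\Phi_j=\sum_{l\le n+L}U_{u_j}^{m,l}\,\widetilde U_{u-u_j}^{l,n},$$
where both arrays are the identity at time zero. The first of these kernels is $\widetilde U_u^{m,n}$ and the last is $U_u^{m,n}$.

Let $w=u_{j+1}-u_j$. We pass from $\Phi_{j+1}$ to $\Phi_j$ by three replacements. First replace $U_{u_{j+1}}^{m,l}$ by $\sum_{i\le k+L}U_{u_j}^{m,i}U_w^{i,l}$. Next replace $U_w$ by $\widetilde U_w$. Last, replace $\widetilde U_w\widetilde U_{u-u_{j+1}}$ by $\widetilde U_{u-u_j}$. By (2.6), Proposition 2.2 and (4.1), the errors are at most $e^{Ck^2}$ times $t^{L\alpha}$, $e_{k+L}(s)$ and $t^{L\alpha}$, respectively. Hence
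$$e_k(t)\le e^{Ck^2}t^{-1}\bigl(e_{k+L}(t^2\vee\varepsilon)+t^{L\alpha}\bigr).$$
Iterate along $t_j=t^{2^j}$ until the scale $\varepsilon$ is reached, and use (4.2) there. Since $t_0t_1\cdots t_j\ge t_j^2$, we obtain
$$e_k(t)\le\sum_{j\ge0}e^{C_k(j+1)^3}\,t^{2^j(L\alpha-2)}\lesssim t^{L\alpha-2}.\qquad∎$$

The next result removes the hypothesis (2.7). It shows that the choice of $\theta_\varepsilon$ controls the true process as well as its formal series.

**Theorem 4.2.** *For every $T$ and $q$ there is an $A$ such that (2.7) holds for all $t\le T$ and all small $\varepsilon$.*

*Proof.* We first find an $A$ depending only on $d$ that works up to a small time $t_0$. We use induction on $t\in\mathbb T$; the case $t=\varepsilon$ is (2.3). Suppose that the bound holds at all $s<t\le t_0$. Proposition 4.1 with large $L$, together with (4.1), gives
$$\|W_s-p_s\|_1\le\eta:=C(A,q)\,t_0^\alpha,\qquad s<t.$$
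In the rest of this step, $c$ denotes constants depending only on $d$, and $\eta$ is taken small in terms of $A$.

Interpolating between $L^1$ and $L^\infty$ gives $\|W_s\|_3\le cs^{-d/3}$. Put $m_s(b)=\int W_s(x)e^{b\cdot x}dx$. If $s|b|^2\le1$, Cauchy–Schwarz and the induction hypothesis give
$$m_s(b)\le e^{1/2}+C(A)\eta^{1/2}\le2.$$
By (2.3), $m_s(b)$ is submultiplicative in $s$. Split $s$ into pieces of length at most $|b|^{-2}$, or use $m_\varepsilon(b)=ae^{\varepsilon|b|^2/2}$ if $\varepsilon|b|^2>1$. In both cases $m_s(b)\le ce^{cs|b|^2}$, so
$$\int W_s(x)^2e^{2b\cdot x}dx\le\|W_s\|_3^{3/2}m_s(4b)^{1/2}\le cs^{-d/2}e^{cs|b|^2}.$$
Write $t=s_1+s_2$ with $s_1,s_2\ge t/3$. By (2.3) and Cauchy–Schwarz,
$$W_t(x)\le ct^{-d/2}e^{ct|b|^2-b\cdot x}.$$
Optimizing in $b$ gives $W_t\le A_0p_{A_0t}$, with $A_0\ge2$ depending only on $d$. Choose $A=A_0$, and then $t_0$. This closes the induction. The bound extends to $[0,T]$ by (2.3), with a larger constant. ∎

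## 5. Construction of the limit

In this section, we prove convergence and the Markov property. Call a family of random elements $\mu$ of $\mathcal B$ *tame* if $\|\mathbf E\mu^{\otimes k}\|_2$ is bounded over the family for every $k$. By (2.4), Proposition 2.2 and Theorem 4.2, running the chain for a time at most $T$ preserves tameness. So does adding a fixed element of $\mathcal B$.

If $\mu$ and $\nu$ are tame and independent, then for all integers $p\ge1$,
$$\mathbf E|\mu^{\otimes m}K\nu^{\otimes n}|^p\le(\mathbf E\mu^{\otimes mp})\,|K|^{\otimes p}\,(\mathbf E\nu^{\otimes np})\lesssim\|K\|^p.\tag{5.1}$$

**Proposition 5.1.** *Let $\mu,\nu$ be tame and independent, and let $w\in\mathbb T$ with $w\le1/2$. Run the chain from $\mu$, independently of $\nu$, and put $Z=\langle X_w,\nu\rangle$ and $z=\langle\mu,P_w\nu\rangle$. For every even $k$,*
$$\mathbf E(Z-z)^k\lesssim w^{k\alpha/2}.\tag{5.2}$$
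*For $L$ large enough,*
$$\mathbf E\Bigl|G_w(\mu,\nu)-e^{-z}\sum_{r\le L}\widehat G_{w,r}(\mu,\nu)\Bigr|\lesssim w^2.\tag{5.3}$$

*Proof.* Apply (2.5) with $M=n+L$, Propositions 2.2 and 4.1, and (5.1). In every $L^p(\mathbf P)$ we get
$$\mathbf E[Z^n\mid\mu,\nu]=\sum_m\mu^{\otimes m}\widetilde U_w^{m,n}\nu^{\otimes n}+O(w^{L\alpha-2}).$$
The sum equals $(-\partial_\lambda)^n$ of $e^{-\lambda z}\sum_{r\le L}\widehat G_{w,r}(\mu,\lambda\nu)$ at $\lambda=0$. Since $z$ is bounded in every $L^p$, the binomial formula gives
$$\mathbf E[(Z-z)^k\mid\mu,\nu]=(-\partial_\lambda)^k\sum_{r\le L}\widehat G_{w,r}(\mu,\lambda\nu)\Big|_{\lambda=0}+O(w^{L\alpha-2}).\tag{5.4}$$
A kernel of $\Gamma_{w,r}$ with $r\ge1$ has at most $r+1\le2r$ legs on the side of $\nu$. Hence a term of degree $k$ in $\nu$ has total order at least $k/2$. By (3.7) and (5.1), it is $O(w^{k\alpha/2})$ in every $L^p$. Taking $L$ large proves (5.2).

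Now choose an even $k\ge4/\alpha$, and expand $e^{-Z}$ about $z$ up to degree $k-1$. As $Z,z\ge0$, the remainder is at most $(Z-z)^k$. Insert (5.4). The terms of degree at least $k$ in $\nu$, which are missing from the resulting sum, are $O(w^2)$. This proves (5.3). ∎

Extend $X$ to real times by linear interpolation. Let $\mathcal M$ be the space of Radon measures on $\mathbb R^d$ with the vague topology.

**Theorem 5.2.** *Let $d\in\{2,3\}$, $q\in\mathbb R$ and $f\in\mathcal B$. As $N\to\infty$, the chain (1.2) started from $f$ converges in law in $C([0,\infty),\mathcal M)$ to a process $\bar X$.*

*Proof.* Let $g\ge0$ be smooth with compact support. Apply (5.2) with $\mu=X_s$ and $\nu=g$. Since $\|P_wg-g\|_2\lesssim w$, we get
$$\mathbf E\langle X_{s+w}-X_s,g\rangle^k\lesssim w^{k\alpha/2}\tag{5.5}$$
for every even $k$. Kolmogorov's criterion gives tightness.

Fix such functions $g_1,\dots,g_l$ and times $t_1<\dots<t_l$ in $\mathbb T$. We compare $\mathbf E\exp\{-\sum_i\langle X_{t_i},g_i\rangle\}$ with the same expectation for $X^*$. Run an independent chain with step $\varepsilon/M$ backward from time $t_l$, starting from $g_l$ and adding $g_i$ at each earlier time $t_i$. Let $Y_u$ be its state at time $u$. This family is tame. By (2.1) and the Markov property,
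$$\mathbf E\Bigl[\exp\Bigl\{-\sum_{t_i\ge u}\langle X^*_{t_i},g_i\rangle\Bigr\}\Bigm|X^*_u=f'\Bigr]=\mathbf Ee^{-\langle f',Y_u\rangle}.$$

Let $\sigma=\varepsilon^{\delta/2}$. Divide $[0,t_l]$ at grid points $u_j$, including the $t_i$, into $O(1/\sigma)$ intervals of length at most $\sigma$. The quantities
$$H_j=\mathbf E\exp\Bigl\{-\sum_{t_i<u_j}\langle X_{t_i},g_i\rangle-\langle X_{u_j},Y_{u_j}\rangle\Bigr\}$$
interpolate between the two expectations. With $w=u_{j+1}-u_j$, we have
$$|H_{j+1}-H_j|\le\mathbf E\bigl|G_w(X_{u_j},Y_{u_{j+1}})-G^*_w(X_{u_j},Y_{u_{j+1}})\bigr|\lesssim\sigma^2+\varepsilon^\delta.$$
The last step uses (5.3) for both models, and then (3.7) and (5.1). The two expectations thus differ by $O(\varepsilon^{\delta/2})$, uniformly in $M$.

For arbitrary $N,N'$, compare both chains with the one of step $1/(NN')$, and use (5.5) to round the times. It follows that the joint Laplace functionals form a Cauchy sequence. With tightness, this proves the theorem. ∎

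The bound $\mathbf E_fX_t\le W_t*f$ and Theorem 4.2 show that $\bar X_t$ has finite expected mass and a bounded mean density. Together with (2.1), they also show that $G_t$ is Lipschitz in each argument for the $L^1$ norm, uniformly in $\varepsilon$, when the other argument is fixed. Hence $G_t(f,g)$ converges to $\bar G_t(f,g):=\mathbf E_fe^{-\langle\bar X_t,g\rangle}$ for all $f,g\in\mathcal B$.

**Theorem 5.3.** *For $f,g\in\mathcal B$ we have $\bar G_t(f,g)=\bar G_t(g,f)$. The process $\bar X$ is time-homogeneous Markov in its natural filtration $(\mathcal F_s)$. More precisely, for $s\ge0$, $t>0$ and $w_j=2^{-j}$, almost surely,*
$$\mathbf E_f\bigl[e^{-\langle\bar X_{s+t},g\rangle}\bigm|\mathcal F_s\bigr]=\lim_{j\to\infty}\bar G_{t-w_j}(P_{w_j}\bar X_s,g).\tag{5.6}$$

*Proof.* Duality follows from (2.1). Apply (5.2) with $k=2$ and $\mu=X_s$, taking for $\nu$ the state at time $t-w$ of an independent chain started from $g$. By duality,
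$$\mathbf E\bigl|G_t(X_s,g)-G_{t-w}(P_wX_s,g)\bigr|\lesssim w^{\alpha/2}.$$
The Gaussian bound makes the expected mass far from the origin uniformly small. Hence $P_wX_s$ converges in law in $L^1(\mathbb R^d)$, jointly with the path. For a bounded continuous functional $F$ of the path up to time $s$, we can therefore pass to the limit and get
$$\Bigl|\mathbf E\Bigl[F\bigl(e^{-\langle\bar X_{s+t},g\rangle}-\bar G_{t-w}(P_w\bar X_s,g)\bigr)\Bigr]\Bigr|\lesssim\|F\|_\infty w^{\alpha/2}.$$
So the conditional expectation is within $O(w^{\alpha/2})$ of $\bar G_{t-w}(P_w\bar X_s,g)$ in $L^1(\mathbf P)$. These errors are summable along $w_j$, which proves (5.6). Its right-hand side is a function of $\bar X_s$ that does not depend on $s$ or $f$. ∎

## 6. The short-time expansion

In this section, we show that both the competition and the noise survive in the limit.

**Theorem 6.1.** *There is a function $b$, depending only on $d$, such that for smooth compactly supported $f,g\ge0$, as $t\downarrow0$,*
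$$-\log\bar G_t(f,g)=\bigl(1+b(t)+qt\bigr)\langle f,g\rangle+\frac t2\int\bigl(f\Delta g-f^2g-fg^2\bigr)dx+o(t).\tag{6.1}$$
*It satisfies*
$$b(t)=\frac t{8\pi}\log\frac1t\quad(d=2),\qquad b(t)=\frac{\sqrt t}{4\pi^{3/2}}+O(t^{9/10})\quad(d=3).$$

*Proof.* By (5.3) with deterministic arguments and by (3.7),
$$-\log G_t(f,g)=\sum_{r\le L}\Gamma_{t,r}(f,g)+O(t^2),$$
uniformly in $\varepsilon$. The terms $r=0$ and $r=1$ give $\langle f,g\rangle$ and the integral in (6.1), with error $O(t^2)$; see (3.4).

For $r\ge2$, a kernel with at least three legs contributes $O(t^{2\alpha+d/4})=o(t)$, by (3.6). The two-leg kernel is even, so it contributes $\kappa_r(t)\langle f,g\rangle+O(t^{1+r\alpha})$. For $r>R$ we have $\kappa_r(t)=o(t)$. For $r\le R$, the only dependence on $q$ is the term $qt$ in $\kappa_R$.

Let $b(t)$ be the lower limit as $\varepsilon\to0$ of $\sum_{r\le R}\kappa_r(t)$ at $q=0$, with $t$ rounded to the grid. Then (6.1) follows. By (3.5), at $q=0$,
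$$\kappa_2(t)\to\frac12\int_0^1\bigl[t(1-s)-(t-s)^+\bigr](4\pi s)^{-d/2}ds.$$
This equals $(t/8\pi)\log(1/t)$ for $d=2$ and $(\sqrt t-t)/(4\pi^{3/2})$ for $d=3$. In the latter case $\kappa_4(t)=O(t^{9/10})$. ∎

The term $f^2g$ shows that $-\log\bar G_t$ is not additive in $f$, so the branching property fails. The term $fg^2$ shows that $\bar X$ is random. Different values of $q$ give different laws. Finally, $b(t)/t\to\infty$, which is the trace of the infinite growth rate.

## 7. The flow in the growth parameter

In this section, we couple all values of $q$. Give the vertices independent labels so that those with label at most $q$ have intensity $e^{\varepsilon(\theta_\varepsilon+q)}\varepsilon^{-2}$. Let $X(q)$ use only these vertices, with common arrows and seeds. Then $X_t(q)$ increases with $q$. On a tree, this is the coupling of Aldous and Pitman (1998).

**Theorem 7.1.** *For $f\in\mathcal B$ and $q_1<\dots<q_p$, the vector $(X(q_1),\dots,X(q_p))$ converges in law in $C([0,\infty),\mathcal M)^p$. The limits define a path-valued process $\{\bar X(q):q\in\mathbb R\}$. For $q<q'$, almost surely, $\bar X_t(q)\le\bar X_t(q')$ for all $t\ge0$.*

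*Proof.* Tightness follows from Theorem 5.2, and the order passes to the limit. For uniqueness, we run the preceding argument with a level $l\in\{1,\dots,p\}$ attached to each leg. We check the three places where the model enters.

*The dual.* A vertex has level $l$ if its label lies in $(q_{l-1},q_l]$, where $q_0=-\infty$. For an initial state $f_1\le\dots\le f_p$, generate seeds of level $l$ from $f_l-f_{l-1}$, where $f_0=0$. Generate marks of level $l$ from a test function $g_l$. Then $\mathbf E\exp\{-\sum_l\langle X_t(q_l),g_l\rangle\}$ is the probability that, for every $l$, no mark of level $l$ is reached using only seeds and vertices of level at most $l$.

The *entry level* of a vertex is the least $l$ at which it is reached. Its *exit level* is the largest $l$ for which a path of vertices of level at most $l$ leads from it to a mark of level $l$. Let $Y_l$ be the sum of $\pi(\cdot-z)$ over the first-layer vertices of exit level $l$. The probability above equals $\mathbf E\exp\{-\sum_l\langle f_l,Y_l\rangle\}$. The same holds with marks at several times. The sum $\sum_lY_l$ is dominated by the scalar dual at $q_p$, and so is tame.

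*The percolation bounds.* Every alternating sum in Proposition 2.1 still vanishes unless its vertices are covered in the graph at $q_p$. In the proof of (2.6), count the crossing arrows whose initial vertex has entry level at most the exit level of their final vertex. Their number is conditionally Poisson with mean $\sum_l\langle X^I(q_l),Y_l^J\rangle$. Thus Proposition 2.1 holds with the kernels $V$ at $q_p$. Summing over levels, and passing from increments to the $f_l$, costs only a constant factor per leg. The required Gaussian bound is Theorem 4.2 at $q_p$.

*The series.* Put $\bar g_l=g_l+\dots+g_p$ and $\bar g_{p+1}=0$, and let $a_l(h)$ correspond to $q_l$. Formula (3.1) becomes
$$\Gamma_\varepsilon=\sum_l\frac{a_l(h)}{(h\varepsilon)^2}\int(1-e^{-h\pi*f_l})\bigl(e^{-h\pi*\bar g_{l+1}}-e^{-h\pi*\bar g_l}\bigr)dz.$$
Its order zero is $\sum_l\langle f_l,P_\varepsilon g_l\rangle$, its kernels have the same form as before, and (3.2) is unchanged. If only $g_l$ is nonzero, $\Gamma_t$ reduces to the scalar series at $q_l$. The two-leg part is linear in $g$, so it is the sum of the scalar two-leg parts and satisfies (3.7). Order one consists of the same Riemann sums as (3.4). For the remaining kernels, the induction in Theorem 3.3 uses only Proposition 3.2(i), and it applies unchanged.

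Propositions 4.1 and 5.1 and the interpolation in Theorem 5.2 use only these ingredients. Hence the joint Laplace functionals converge. The limit laws are consistent as the set of parameters varies, and Kolmogorov's extension theorem gives the flow. ∎

## References

Abraham, R. and Delmas, J.-F. (2012). A continuum-tree-valued Markov process. *Ann. Probab.* **40** 1167–1211.

Aizenman, M. and Newman, C. M. (1984). Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* **36** 107–143.

Aldous, D. and Pitman, J. (1998). Tree-valued Markov chains derived from Galton–Watson processes. *Ann. Inst. Henri Poincaré Probab. Stat.* **34** 637–686.

Berestycki, J., Fittipaldi, M. C. and Fontbona, J. (2018). Ray–Knight representation of flows of branching processes with competition by pruning of Lévy trees. *Probab. Theory Related Fields* **172** 725–788.

Bolthausen, E. (1993). On the construction of the three dimensional polymer measure. *Probab. Theory Related Fields* **97** 81–101.

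Brydges, D. C., Fröhlich, J. and Sokal, A. D. (1983). A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. *Comm. Math. Phys.* **91** 141–186.

Cardy, J. L. and Sugar, R. L. (1980). Directed percolation and Reggeon field theory. *J. Phys. A* **13** L423–L427.

Dawson, D. A. and Hochberg, K. J. (1979). The carrying dimension of a stochastic measure diffusion. *Ann. Probab.* **7** 693–703.

Durrett, R. and Perkins, E. A. (1999). Rescaled contact processes converge to super-Brownian motion in two or more dimensions. *Probab. Theory Related Fields* **114** 309–399.

Etheridge, A. M. (2004). Survival and extinction in a locally regulated population. *Ann. Appl. Probab.* **14** 188–214.

Evans, S. N. and Perkins, E. A. (1994). Measure-valued branching diffusions with singular interactions. *Canad. J. Math.* **46** 120–168.

Heydenreich, M., van der Hofstad, R., Last, G. and Matzke, K. (2019). Lace expansion and mean-field behavior for the random connection model. arXiv:1908.11356.

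Hutzenthaler, M. and Wakolbinger, A. (2007). Ergodic behavior of locally regulated branching populations. *Ann. Appl. Probab.* **17** 474–501.

Janssen, H. K. (1981). On the nonequilibrium phase transition in reaction-diffusion systems with an absorbing stationary state. *Z. Phys. B* **42** 151–154.

Le, V., Pardoux, E. and Wakolbinger, A. (2013). "Trees under attack": a Ray–Knight representation of Feller's branching diffusion with logistic growth. *Probab. Theory Related Fields* **155** 583–619.

Li, Z. (2014). Path-valued branching processes and nonlocal branching superprocesses. *Ann. Probab.* **42** 41–79.

Li, Z., Pardoux, E. and Wakolbinger, A. (2022). The height process of a continuous-state branching process with interaction. *J. Theoret. Probab.* **35** 142–185.

Mueller, C. and Tribe, R. (1995). Stochastic p.d.e.'s arising from the long range contact and long range voter processes. *Probab. Theory Related Fields* **102** 519–545.

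Mytnik, L. (1998). Weak uniqueness for the heat equation with noise. *Ann. Probab.* **26** 968–984.

Mytnik, L. (1999). Uniqueness for a competing species model. *Canad. J. Math.* **51** 372–448.

Polchinski, J. (1984). Renormalization and effective Lagrangians. *Nuclear Phys. B* **231** 269–295.

van den Berg, J. and Kesten, H. (1985). Inequalities with applications to percolation and reliability. *J. Appl. Probab.* **22** 556–569.
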